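\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\CC}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\PU}{\mathrm{PU}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}

\title{Line arrangements give only finitely many ball quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1983, Hirzebruch constructed quotients of the complex ball $\BB^2$ from line arrangements in $\PP^2$. We prove that his construction succeeds for only finitely many weighted arrangements, even when unequal weights, cusps and contractions are allowed. We also prove that the more general construction of Couwenberg--Heckman--Looijenga yields only finitely many commensurability classes of lattices in dimension 2. Both results follow from a finiteness theorem for Dunkl line arrangements with bounded multiplicities.
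\end{abstract}

\section{Introduction}

In 1983, Hirzebruch \cite{Hir83} found three line arrangements with the following property: after the multiple points are blown up, some cover of the plane branched along the arrangement is a compact ball quotient. Barthel--Hirzebruch--H\"ofer \cite{BHH} let the branch index vary from curve to curve and allowed cusps and contractions. They obtained many more examples, some of them non-arithmetic. The case in which the ball quotient is $\PP^2$ itself was recently classified in \cite{P2}, and it has two solutions. The general case raises a basic question:
\begin{quote}
\it Can line arrangements in $\PP^2$ produce infinitely many ball quotients?
\end{quote}

Let $\cA$ be a finite set of lines in $\PP^2$. A point on exactly two of them is a \emph{double point}, and a point on three or more is a \emph{multiple point}. Let $Y$ be the blow-up of $\PP^2$ at the multiple points, and let $D\subset Y$ be the union of the strict transforms $L_i$ of the lines and the exceptional curves $E_p$. Give each component $C$ of $D$ a weight $b_C$, which is a non-zero integer or $\infty$, with $b_C\neq1$ when $C$ is a line.

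\begin{definition}\label{def:bq}
These data form a \emph{ball quotient arrangement} if there is a finite Galois cover $\pi:W\to Y$ with $W$ smooth, unbranched outside $D$ and of ramification index $|b_C|$ over each $C$ of finite weight, such that:
\begin{enumerate}
\item the curves over the components of negative or infinite weight are pairwise disjoint, and those of the first kind are $(-1)$-curves;
\item blowing down these $(-1)$-curves gives the smooth toroidal compactification of a torsion-free ball quotient $X$, whose boundary (possibly empty) consists of the curves of the second kind;
\item the curves over the components of positive finite weight are totally geodesic in $X$.
\end{enumerate}
The lifts to $\BB^2$ of the elements of the Galois group form a lattice $\Gamma<\PU_{1,2}$.
\end{definition}

Condition (3) is automatic for weights $\geq2$, since the curves are then fixed by isometries.

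\paragraph{Two examples.}
The complete quadrilateral, with weight 5 on its six lines and four exceptional curves, is one of Hirzebruch's original examples. The dual Hesse arrangement, with weight 2 on its nine lines and weight $-4$ on its twelve exceptional curves, is one of the two solutions in \cite{P2}. There the negative weights undo the blow-up.
\medskip

The following theorem answers the question.

\begin{theorem}\label{main}
Up to projective equivalence, there are only finitely many ball quotient arrangements, weights included. Their lattices $\Gamma$ lie in finitely many conjugacy classes.
\end{theorem}

Couwenberg--Heckman--Looijenga \cite{CHL} extended the construction. They start from a \emph{Dunkl system} (\S\ref{sec:dunkl}) and replace integrality of the weights by the weaker \emph{Schwarz condition} (\S\ref{sec:schwarz}), which allows one to divide by symmetries of the arrangement. Infinitely many arrangements now occur, among them \emph{monomial} ones. A monomial arrangement consists of the lines $(x^m-y^m)(y^m-z^m)(z^m-x^m)=0$ and some subset of the coordinate lines.

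\begin{theorem}\label{main-chl}
Consider the irreducible Dunkl systems on $\CC^3$ with positive weights that satisfy the Schwarz condition in codimension one. Up to projective equivalence, all but finitely many of their arrangements are monomial. The lattices uniformizing such systems lie in finitely many commensurability classes.
\end{theorem}

It is a well-known question whether $\PU_{1,2}$ has infinitely many commensurability classes of non-arithmetic lattices (see \cite{DPP}). By Theorem~\ref{main-chl}, these constructions cannot supply infinitely many. Both theorems are deduced from a statement with no integrality hypothesis.

\begin{theorem}\label{main-dunkl}
For each $r$, up to projective equivalence, only finitely many line arrangements with at most $r$ lines through each point carry an irreducible Dunkl system with positive weights.
\end{theorem}

\begin{remarks}
(1) The bound on the number of lines in Theorem~\ref{main-dunkl} is effective but very large. This paper does not determine the finite list in Theorem~\ref{main}.

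(2) The monomial arrangements show that the bound on multiplicities in Theorem~\ref{main-dunkl} cannot be dropped.

(3) The restriction to lines matters. Uluda\u g \cite{Ulu} constructed infinite towers of ball quotient orbifolds over $\PP^2$ whose branch loci contain curves of higher degree.
\end{remarks}

\paragraph{Methods.}
Hirzebruch proportionality gives one linear equation for each line. These equations single out a Hermitian metric on $\CC^3$, so it makes sense to speak of the angle between two lines of $\cA$. The plan is to show that angles cannot be small, apart from a controlled exception, and then to use the compactness of $\PP^2$.

The metric also defines a one-parameter family of flat connections. A Bochner argument on Panov's polyhedral K\"ahler metric shows that $\cA$ is rigid, and rigidity forces the whole family to preserve Hermitian forms. This property passes to the rank 2 connection at each multiple point. There it implies an identity between two hypergeometric periods. The two periods have different orders of magnitude when two lines approach each other, and this bounds the angle.

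\paragraph{Historical context.}
The classifications in \cite{BHH,Tre,CHL} determine the admissible weights on given arrangements, chiefly those of finite reflection groups. They do not limit the arrangements themselves. Among results that do, \cite{P2} treats the case without blow-ups, and Panov \cite{Pan18} treats real arrangements with equal weights.

The passage from proportionality to Dunkl systems (Proposition~\ref{prop:dunkl}) is due to de Borbon--Panov \cite{dBP26}. They also showed that a general Dunkl connection on $\CC^2$ preserves no non-zero Hermitian form \cite{dBP22}. Section~\ref{sec:local} gives a quantitative obstruction of that kind. The first integration by parts in \S\ref{sec:vanishing} adapts the classical proof that logarithmic forms with unitary coefficients are closed (cf.\ \cite{Tim}).

\paragraph{Future directions.}
A complete list in Theorem~\ref{main} would require the configurations of at most eight weighted points that satisfy the period identity \eqref{eq:period}. It is also natural to ask whether all but finitely many Dunkl line arrangements are monomial.

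\paragraph{Structure of paper.}
Section~\ref{sec:background} collects background. Section~\ref{sec:numerical} derives the numerical constraints. Section~\ref{sec:rigidity} proves rigidity and its consequence for monodromy. Section~\ref{sec:local} studies the lines through one point. Section~\ref{sec:proofs} proves the three theorems.

\section{Background}\label{sec:background}

\paragraph{Conventions.}
Write $V=\CC^3$ and $U=\PP^2-\bigcup_iL_i$. The line $L_i$ corresponds to a plane $H_i\subset V$, and a point $p$ is also viewed as a line in $V$. The notation $i\ni p$ means $p\in L_i$. A sum $\sum'$ runs over multiple points only. Endomorphisms carry the Hilbert--Schmidt norm.

\subsection{Weighted arrangements, Dunkl systems}\label{sec:dunkl}

Given real weights $\kappa_i>0$ on the lines, put
\[
\kappa_0=\frac13\sum_i\kappa_i,\qquad \kappa_p=\frac12\sum_{i\ni p}\kappa_i
\]
for each intersection point $p$. Call $(\cA,\kappa)$ \emph{proportional} if
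\begin{align}
&\kappa_i<\kappa_0\quad\text{and}\quad\kappa_p<\kappa_0 &&\text{for all $i$ and $p$},\tag{P1}\\
&\kappa_i+\sideset{}{'}\sum_{p\in L_i}(\kappa_p-\kappa_i)=\kappa_0&&\text{for all $i$}.\tag{P2}
\end{align}
These conditions depend only on the incidences, and they are unchanged by scaling $\kappa$. Multiplying (P2) by $\kappa_i$ and summing gives
\begin{equation}\label{eq:quadratic}
\sum_i\kappa_i^2+\sideset{}{'}\sum_p\Big(2\kappa_p^2-\sum_{i\ni p}\kappa_i^2\Big)=3\kappa_0^2 .
\end{equation}

Fix a Hermitian inner product on $V$. Let $\alpha_i$ be a unit normal to $H_i$ and let $\ell_i=\langle\,\cdot\,,\alpha_i\rangle$. Let $P_i$ and $P_p$ be the orthogonal projections onto $\CC\alpha_i$ and $p^\perp$. Write $P^\perp=1-P$ and $A_p=\sum_{i\ni p}\kappa_iP_i$. These data form an \emph{irreducible Dunkl system} if the $P_i$ have no common proper non-zero invariant subspace and
\begin{align}
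&\textstyle\sum_i\kappa_iP_i=\kappa_0,\tag{D1}\\
&A_p=\kappa_pP_p\quad\text{at each multiple point},\tag{D2}\\
&P_iP_j=0\quad\text{if $L_i\cap L_j$ is a double point}.\tag{D3}
\end{align}
Given irreducibility, (D1)--(D3) are equivalent to the flatness of
\[
\nabla^s=d-s\sum_i\kappa_iP_i\,\frac{d\ell_i}{\ell_i}\qquad(s\in\CC)
\]
on $V-\bigcup H_i$ \cite[\S2]{CHL}. At a multiple point $p\in L_i$, condition (D2) gives
\begin{equation}\label{eq:local}
\kappa_p-\kappa_i=\sum_{j\ni p,\ j\neq i}\kappa_j\tr(P_iP_j)>0 .
\end{equation}
The inequality holds because at most one line through $p$ is orthogonal to $L_i$.

\subsection{Polyhedral K\"ahler metrics}

\begin{theorem}[Panov {\cite[Theorems 1.7 and 1.12]{Pan09}}]\label{thm:panov}
Suppose that $\kappa_0=1$ and that {\rm(P1)} and \eqref{eq:quadratic} hold. Then $\PP^2$ has a polyhedral K\"ahler metric with cone angle $2\pi(1-\kappa_i)$ along $L_i$. In particular:
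\begin{enumerate}
\item[\rm(K1)] The metric is flat and K\"ahler on $U$.
\item[\rm(K2)] Near a point of $L_i$ lying on no other line, there are holomorphic coordinates $(u,v)$ with $L_i=\{u=0\}$ in which the metric is $|d(u^{1-\kappa_i})|^2+|dv|^2$.
\item[\rm(K3)] Each intersection point has a neighbourhood isometric to a ball about the apex of a metric cone. In suitable holomorphic coordinates, the dilation by $t$ is $\lambda_t(u,v)=(t^au,t^bv)$ with $a,b>0$.
\end{enumerate}
\end{theorem}

The dilations preserve the lines. At a multiple point they preserve three tangent directions, so $a=b$. At a double point the two lines may be taken as the coordinate axes, after a substitution such as $v\mapsto v-cu^n$ that commutes with $\lambda_t$.

Near any point, the squared distance to that point is a continuous K\"ahler potential. Two such potentials differ by a pluriharmonic function. Since $H^{1,1}(\PP^2)$ has dimension 1, after rescaling the metric there is a continuous function $\varphi$ on $V-\{0\}$ with
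\begin{equation}\label{eq:potential}
\varphi(tx)=\varphi(x)+\log|t|^2,\qquad \partial\bar\partial\varphi=\sum_ldw^l\wedge d\bar w^l .
\end{equation}
Here $w^1,w^2$ are any local flat unitary coordinates on $U$.

\subsection{Lattices of bounded covolume}

Wang's theorem \cite{Wang} states that $\PU_{1,2}$ has only finitely many conjugacy classes of lattices of covolume below any given bound.

\begin{lemma}\label{lem:volume}
Let $S$ be a smooth quasi-projective surface. Consider the lattices $\Gamma<\PU_{1,2}$ for which some map $S\to\BB^2/\Gamma$ has image of full measure and lifts locally to biholomorphisms onto open subsets of $\BB^2$. These lattices lie in finitely many conjugacy classes.
\end{lemma}

\begin{proof}
Compactify $S$ by a normal-crossing divisor. Cover the compactification by finitely many coordinate bidiscs, each meeting $S$ in a product of discs and punctured discs, so that slightly smaller bidiscs still cover. The universal cover of such a product is a bidisc, and it maps holomorphically to $\BB^2$. By the Schwarz lemma, the pulled-back volume form is at most a universal constant times the Poincar\'e volume form of the product. The latter has finite integral over the smaller bidisc. So the covolume of $\Gamma$ is bounded in terms of $S$, and Wang's theorem applies.
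\end{proof}

\section{Numerical constraints on ball quotient arrangements}\label{sec:numerical}

The results of this section are known in substance. They are proved here in the form needed later.

\begin{proposition}[cf.\ \cite{BHH,Tre}]\label{prop:prop}
For a ball quotient arrangement, put $\kappa_i=1-1/b_{L_i}$. Then $(\cA,\kappa)$ is proportional, and $\kappa_p=1+1/b_{E_p}$ at each multiple point. In particular, no point lies on more than $8$ lines.
\end{proposition}

\begin{proof}
Let $\Delta=\sum_C(1-1/b_C)C$. Let $N\subset W$ be the sum of the $(-1)$-curves in Definition~\ref{def:bq}. Let $\mathcal K$ be the pullback to $W$ of the log canonical class of the toroidal compactification. The ramification formula gives
\begin{equation}\label{eq:ram}
\pi^*(K_Y+\Delta)=\mathcal K+3N .
\end{equation}
The class $\mathcal K$ has degree zero on $N$ and on the boundary, and positive degree on all other curves.

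Let $\tilde C$ be a component of $\pi^{-1}(C)$. Since $D$ has normal crossings and $W$ is smooth, the components of $\pi^{-1}(C)$ are smooth and disjoint, and they meet the rest of $\pi^{-1}(D)$ transversally. Suppose $b_C$ is positive and finite. After blowing down, $\tilde C$ is an immersed totally geodesic curve whose normal bundle has degree $\tilde C^2+N\cdot\tilde C$. By relative proportionality \cite[Appendix B]{BHH}, this degree is $-\frac13\mathcal K\cdot\tilde C$. So $\mathcal K+3N$ has degree $-3\tilde C^2$ on $\tilde C$. If $b_C<0$ its degree is $-3=3\tilde C^2$, and if $b_C=\infty$ its degree is $0$. In all three cases,
\begin{equation}\label{eq:prop}
(K_Y+\Delta)\cdot C+\frac3{b_C}\,C^2=0 .
\end{equation}

For $C=E_p$ this reads $\kappa_p=1+1/b_{E_p}$. With $H$ the class of a line, it follows that
\[
\tfrac13(K_Y+\Delta)\equiv(\kappa_0-1)H-\sideset{}{'}\sum_p(\kappa_p-1)E_p .
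\]
Now \eqref{eq:prop} for $C=L_i$ is exactly (P2).

Intersecting \eqref{eq:ram} with the pullback of a general line gives $\kappa_0-1>\sum_i\max(\kappa_i-1,0)$. So $\kappa_i<\kappa_0$ for all $i$, and hence $\kappa_p<\kappa_0$ at double points. A general line through a multiple point $p$ gives $\kappa_0-\kappa_p>0$. This proves (P1).

Finally, $\kappa_i\geq\frac12$ and $\kappa_p\leq2$, so at most 8 lines pass through $p$.
\end{proof}

\begin{proposition}[de Borbon--Panov \cite{dBP26}]\label{prop:dunkl}
A weighted arrangement is proportional if and only if it is an irreducible Dunkl system for some inner product.
\end{proposition}

\begin{proof}
Suppose it is proportional. Condition (P1) is the Hilbert--Mumford stability condition for the weighted lines. So $\sum\kappa_i\log\|\ell_i\|^2$, for fixed defining forms $\ell_i$, attains a minimum on the inner products of determinant 1. At the minimum, (D1) holds. Squaring (D1) and taking traces gives
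\[
3\kappa_0^2=\sum_i\kappa_i^2+\sum_p\Big(\tr A_p^2-\sum_{i\ni p}\kappa_i^2\Big).
\]
At a double point the term in brackets is non-negative, and it vanishes only if (D3) holds. At a multiple point $\tr A_p^2\geq2\kappa_p^2$, with equality only if (D2) holds. By \eqref{eq:quadratic}, equality holds everywhere. If the $P_i$ were reducible, they would preserve a line in $V$, and (D1) would give $\kappa_i=\kappa_0$ for some $i$.

Conversely, take the trace of (D1) against $P_i$. With \eqref{eq:local} and (D3), this gives (P2). Taking traces against $P_i$ and $P_p$ gives $\kappa_i\leq\kappa_0$ and $\kappa_p\leq\kappa_0$, and irreducibility makes both inequalities strict.
\end{proof}

\section{Rigidity and monodromy}\label{sec:rigidity}

Throughout this section, $(\cA,\kappa)$ is an irreducible Dunkl system with positive weights.

\subsection{A vanishing statement and its consequences}

\begin{proposition}\label{prop:vanishing}
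Let $B_i\in\End V$ satisfy $B_i=P_i^\perp B_iP_i$. Suppose that for each multiple point $p$ there is $\Lambda_p\in\End V$ with
\begin{equation}\label{eq:star}
P_p^\perp B_i=\Lambda_pP_i\qquad\text{for all }i\ni p .
\end{equation}
Then there is $X\in\End V$ such that $B_i=P_i^\perp XP_i$ for all $i$.
\end{proposition}

The proof is postponed to \S\ref{sec:vanishing}.

\begin{corollary}\label{cor:rigid}
Up to projective equivalence, only finitely many arrangements have the same incidences as $\cA$.
\end{corollary}

\begin{proof}
Consider a first-order deformation $\ell_i+\epsilon\langle\,\cdot\,,\beta_i\rangle$ that preserves the incidences, normalized so that $\beta_i\in H_i$. Represent a multiple point $p$ by a unit vector. Then there is $v_p\in V$ with $\langle p,\beta_i\rangle+\ell_i(v_p)=0$ for all $i\ni p$. So $B_i=\beta_i\otimes\ell_i$ satisfies \eqref{eq:star} with $\Lambda_p=-p\otimes\langle\,\cdot\,,v_p\rangle$. By Proposition~\ref{prop:vanishing}, the deformation is induced by an element of $\End V$.

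Every arrangement with the same incidences is proportional for the same weights, so this argument applies to it as well. Thus every $\mathrm{PGL}_3$-orbit is open in the variety of such arrangements, and there are finitely many orbits.
\end{proof}

\begin{corollary}\label{cor:tangent}
Let $D_i\in\End V$ satisfy $D_i=P_iD_i+D_iP_i$ and $\sum\kappa_iD_i=0$. Put $D_p=\sum_{i\ni p}\kappa_iD_i$, and suppose that $[D_i,A_p]+[P_i,D_p]=0$ whenever $p\in L_i$ is a multiple point. Then there is $X$ with $D_i=[X,P_i]$ for all $i$.
\end{corollary}

\begin{proof}
Multiply the commutator relation by $P_p^\perp$ on the left and by $P_i$ on the right. This shows that $P_i^\perp D_iP_i$ satisfies \eqref{eq:star} with $\Lambda_p=P_p^\perp D_p/\kappa_p$. The adjoints $D_i^*$ satisfy the same hypotheses as the $D_i$. Applying Proposition~\ref{prop:vanishing} twice gives $D_i=P_i^\perp XP_i+P_iX'P_i^\perp$ for some $X,X'$.

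Put $X''=X+X'$ and $D_i'=D_i-[X,P_i]=P_iX''P_i^\perp$. By (D1), $\sum\kappa_iD'_i=0$. Pairing this with $X''$ gives $\sum\kappa_i\|D_i'\|^2=0$.
\end{proof}

Let $\rho_s$ be the monodromy representation of $\nabla^s$. It is an entire function of $s$.

\begin{corollary}\label{cor:real}
For all real $s$ and all loops $\gamma$, one has $\overline{\tr\rho_s(\gamma)}=\tr\rho_s(\gamma^{-1})$.
\end{corollary}

\begin{proof}
Put $\rho'_s(\gamma)=(\rho_{\bar s}(\gamma)^*)^{-1}$. Regard $\rho$ and $\rho'$ as representations over $\CC[[s]]$. Both have the following properties.
\begin{itemize}
\item A loop with winding number $n_i$ about $H_i$ maps to $1+2\pi\sqrt{-1}\,s\sum n_i\kappa_iP_i+O(s^2)$.
\item A meridian $\gamma_i$ of $H_i$ maps to $1+(e^{2\pi\sqrt{-1}s\kappa_i}-1)R_i$ with $R_i$ idempotent.
\item The loop $\gamma_0$ given by scalar multiplication maps to $e^{2\pi\sqrt{-1}s\kappa_0}$.
\end{itemize}
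Suppose that, after conjugating $\rho$, we have $\rho'(\gamma)=\rho(\gamma)+s^{m+1}u(\gamma)+O(s^{m+2})$ for some $m\geq1$. This holds for $m=1$. Then $u$ is an additive homomorphism. Write $u(\gamma_i)=2\pi\sqrt{-1}\,\kappa_iD_i$. The second property gives $D_i=P_iD_i+D_iP_i$, and the third gives $\sum\kappa_iD_i=0$.

For a multiple point $p\in L_i$, rotating $p^\perp$ near $p$ gives a loop $\gamma_p$. It is homologous to $\sum_{j\ni p}\gamma_j$ and commutes with a suitable meridian $\gamma_i$. Compare the terms of order $s^{m+2}$ in
\[
[\rho(\gamma_i)-1,\ \rho(\gamma_p)-1]=0=[\rho'(\gamma_i)-1,\ \rho'(\gamma_p)-1].
\]
The result is $[D_i,A_p]+[P_i,D_p]=0$. By Corollary~\ref{cor:tangent}, $D_i=[X,P_i]$. Conjugating $\rho$ by $1+s^mX$ therefore raises $m$ by one.

By induction, $\tr\rho_s(\gamma)$ and $\tr\rho'_s(\gamma)$ have the same Taylor series. Both are entire, so they are equal.
\end{proof}

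\subsection{Proof of Proposition~\ref{prop:vanishing}}\label{sec:vanishing}

Scale $\kappa$ so that $\kappa_0=1$. Every tuple $(P_i^\perp XP_i)_i$ satisfies \eqref{eq:star}. Subtract one of them to make $(B_i)$ orthogonal to all of them for the inner product $\sum\kappa_i\tr(B_i^*B_i')$. This means that $\sum\kappa_iB_i=0$. It remains to show that every $B_i$ vanishes.

Write $B_i=\beta_i\otimes\ell_i$ with $\beta_i\in H_i$, and put $B_p=\sum_{i\ni p}\kappa_iB_i$.

\medskip
\noindent\underline{Step 1}: $P_pB_p=0$ at every intersection point. Expand
\[
0=\Big\|\sum_i\kappa_iB_i\Big\|^2=\sum_i\kappa_i^2|\beta_i|^2+\sum_p\Big(\|B_p\|^2-\sum_{i\ni p}\kappa_i^2|\beta_i|^2\Big).
\]
Double points contribute zero by (D3). At a multiple point, \eqref{eq:star} and (D2) give
\[
\|P_p^\perp B_p\|^2=\kappa_p^2\|\Lambda_pP_p\|^2=\kappa_p\sum_{i\ni p}\kappa_i\big(|\beta_i|^2-|P_p\beta_i|^2\big).
\]
Substituting and using (P2),
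\[
0=\sideset{}{'}\sum_p\|P_pB_p\|^2+\sum_i\kappa_i\Big(\kappa_0|\beta_i|^2-\sideset{}{'}\sum_{p\in L_i}\kappa_p|P_p\beta_i|^2\Big).
\]
By (D1) and (D2), the last bracket equals $\sum\kappa_j|P_j\beta_i|^2$, summed over the lines $L_j$ that meet $L_i$ in a double point. All terms are non-negative, so all vanish. This proves the claim at multiple points and at double points.

\medskip
\noindent\underline{Step 2}: Two tensors on $\PP^2$. The vector-valued symmetric form
\[
\mathbf B=\sum_i\kappa_i\,\beta_i\otimes\frac{(d\ell_i)^2}{\ell_i}
\]
is invariant under scalars. Its contraction with the Euler vector field is $\sum\kappa_iB_i=0$. So it induces a meromorphic section $\sigma$ of $\mathrm{Sym}^2\Omega^1\otimes T$ on $\PP^2$. Since $\ell_i(\beta_i)=0$, the tensor $\sigma$ is trace-free.

Let $x\in H_i$ be general and let $y\in H_i$. The ratio $c_p=\ell_j(y)/\ell_j(x)$ depends only on the point $p=L_i\cap L_j$. By Step 1, $B_py\in p\subset H_i$. Hence
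\[
\ell_i\big(\mathbf B_x(y,y)\big)=\sum_{p\in L_i}c_p\,\ell_i(B_py)=0 .
\]
So $\sigma$ sends pairs of vector fields tangent to $L_i$ to vector fields tangent to $L_i$. Its polar part also takes values tangent to $L_i$. In any local coordinates with $L_i=\{u=0\}$, away from the other lines, this says:
\begin{equation}\label{eq:adapted}
u\,\sigma^v_{uu},\quad u^{-1}\sigma^u_{vv},\quad\text{and the remaining components of $\sigma$ are holomorphic.}
\end{equation}

Take the metric of Theorem~\ref{thm:panov} and the function $\varphi$ of \eqref{eq:potential}. Then $\tau=\partial\varphi(\mathbf B)$ descends to a smooth symmetric $(2,0)$-tensor on $U$. In an affine chart, $\tau=\tau^0+\partial\varphi(\sigma)$, where $\tau^0$ is a constant linear combination of the forms $(d\ell_i)^2/\ell_i$.

In flat unitary coordinates, put $\sigma^l_j=\sum_m\sigma^l_{mj}\,dw^m$ and $\tau_j=\sum_m\tau_{mj}\,dw^m$. Write $d\sigma$ for the tensor with components $d\sigma^l_j$. By \eqref{eq:potential},
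\begin{equation}\label{eq:dbar}
\bar\partial\tau_j=\eta_j:=\sum_ld\bar w^l\wedge\sigma^l_j .
\end{equation}
The $(1,1)$-forms $\eta_j$ are primitive because $\sigma$ is trace-free.

\medskip
\noindent\underline{Step 3}: Estimates. In the coordinates (K2), take $w^1=u^{1-\kappa_i}$ and $w^2=v$. Put $\theta=|u|^{\kappa_i-1}+|u|^{-\kappa_i}$. Then \eqref{eq:adapted} gives
\begin{equation}\label{eq:est-line}
\sigma^l_j=O(\theta)\,du+O(1)\,dv,\qquad d\sigma^l_j=O(\theta)\,du\wedge dv,\qquad \tau_j=O(\theta)\,du+O(1)\,dv .
\end{equation}
Since $0<\kappa_i<1$, the tensors $\sigma$, $d\sigma$ and $\tau$ are locally $L^2$ away from the intersection points.

Let $S_\epsilon$ be the set of points at distance between $\epsilon$ and $2\epsilon$ from an intersection point $p$. We claim that, as $\epsilon\to0$,
\begin{equation}\label{eq:est-point}
\|\sigma\|_{L^2(S_\epsilon)}=O(\epsilon),\qquad\|d\sigma\|_{L^2(S_\epsilon)}\to0,\qquad\|\tau\|_{L^2(S_\epsilon)}\to0 .
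\end{equation}
To see this, first note that $\lambda_t^*\sigma$ converges as $t\to0$ to a tensor $\sigma_0$ with $d\sigma_0=0$.
\begin{itemize}
\item At a double point, \eqref{eq:adapted} holds along both axes. So $\sigma^v_{uu}$ is a holomorphic multiple of $v/u$, the component $\sigma^u_{vv}$ is a holomorphic multiple of $u/v$, and the other components are holomorphic. Every term has positive weight under $\lambda_t$, and $\sigma_0=0$.
\item At a multiple point, $\lambda_t$ is scalar and $\sigma_0$ is the leading term $\sum_{i\ni p}\kappa_iP_p\beta_i\otimes(d\ell_i)^2/\ell_i$. Its contraction with the radial field is $P_pB_p=0$. In flat coordinates centred at the apex, the holomorphic 1-forms $(\sigma_0)^l_j$ are thus invariant under the radial field and vanish on it. By Cartan's formula, their differentials are killed by that field. A 2-form on a surface with this property is zero.
\end{itemize}
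By the maximum principle, the holomorphic functions in \eqref{eq:adapted} converge along the lines too. So $\lambda_t^*\sigma\to\sigma_0$ and $d\lambda_t^*\sigma\to0$ in $L^2$ on a fixed shell. In the same way $\lambda_t^*\tau^0\to0$ in $L^2$. Also $\lambda_t^*\partial\varphi\to0$ uniformly, because $\varphi$ is the squared distance to $p$ plus a pluriharmonic function. Hence $\lambda_t^*\tau\to0$ in $L^2$. Rescaling, in real dimension 4, gives \eqref{eq:est-point}.

\medskip
\noindent\underline{Step 4}: Integration by parts. The forms
\[
\Theta_1=\sum_{j,l}\sigma^l_j\wedge\overline{d\sigma^l_j},\qquad \Theta_2=\sum_j\tau_j\wedge\bar\eta_j
\]
do not depend on the flat unitary coordinates, so they are defined on all of $U$. Their types are $(1,2)$ and $(2,1)$.

Let $\chi_\epsilon$ vanish within distance $\epsilon$ of the intersection points and equal 1 beyond distance $2\epsilon$, with $|d\chi_\epsilon|=O(1/\epsilon)$. On the support of $\chi_\epsilon$, take logarithmic cut-off functions $\psi$ of the distance to the lines. These vanish near the lines, increase to 1, and satisfy $\|d\psi\|_{L^2}\to0$.

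In the coordinates (K2), $\psi$ depends only on $u$. By type, only the $dv$-coefficients of the $\sigma^l_j$ enter $d\psi\wedge\Theta_1$ and $d\psi\wedge\Theta_2$. These coefficients are bounded by \eqref{eq:est-line}. Hence the two products are $O(|d\psi|\,|d\sigma|)$ and $O(|d\psi|\,|\tau|)$, and their integrals tend to 0.

Now $d\Theta_1$ is a non-zero constant times $|d\sigma|^2$ times the volume form. Stokes' theorem and \eqref{eq:est-point} give
\[
\Big|\int\chi_\epsilon\,d\Theta_1\Big|=\Big|\int d\chi_\epsilon\wedge\Theta_1\Big|\leq\frac{C}{\epsilon}\sum_p\|\sigma\|_{L^2(S_\epsilon)}\|d\sigma\|_{L^2(S_\epsilon)}\longrightarrow0 .
\]
So $d\sigma=0$, and hence $d\bar\eta_j=0$.

By \eqref{eq:dbar}, $d\Theta_2=\sum_j\eta_j\wedge\bar\eta_j$. The $\eta_j$ are primitive, so this is a non-zero constant times $|\sigma|^2$ times the volume form. The same argument, with $\tau$ in place of $d\sigma$, gives $\sigma=0$.

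The polar part of $\sigma$ along $L_i$ therefore vanishes. So $\beta_i$ is proportional to a general $x\in H_i$, and $\beta_i=0$. \qed

\section{The lines through a multiple point}\label{sec:local}

Keep the Dunkl system of Section~\ref{sec:rigidity} and fix a multiple point $p$. In this section, all indices run over the lines through $p$. Put $\mu_k=\kappa_k/\kappa_p$. Then $0<\mu_k<1$ by \eqref{eq:local}, $\sum\mu_k=2$, and $\sum\mu_kP_k=1$ on $p^\perp$.

Choose unitary coordinates on $p^\perp$, and write $x=(z,1)$. The line $L_k$ becomes a point $z_k\in\CC\cup\{\infty\}$. Put
\[
m_k=\frac{\bar z_k}{1+|z_k|^2},\qquad \Pi(z)=\prod_k\ell_k(z,1)^{\mu_k},\qquad q(z)=\sum_k\frac{\mu_km_k}{z-z_k},\qquad I=\int_\CC|\Pi|^{-2}\,d\mathrm{Area}.
\]
A point at $\infty$ is omitted from the sums. The integral $I$ is finite because all $\mu_k<1$.

\subsection{A period identity}

\begin{proposition}\label{prop:period}
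Let $z_a\neq z_b$ be finite, and suppose that the open segment between them contains no $z_k$. For any branch of $\Pi$ on this segment,
\begin{equation}\label{eq:period}
\int_{z_a}^{z_b}\Pi\,q\,dz+\frac\pi I\;\overline{\int_{z_a}^{z_b}\Pi^{-1}\,dz}=0 .
\end{equation}
\end{proposition}

\begin{proof}
\emph{The local equation.} Let $\gamma$ be a loop in $p^\perp-\bigcup H_k$. As $t\to0$, the restriction of $\nabla^{s/\kappa_p}$ to the loop $p+t\gamma$ converges to $d-s\sum\mu_kP_k\,d\ell_k/\ell_k$. This is the direct sum of a trivial connection and a connection on $p^\perp$. So the monodromy of the latter also satisfies the trace identity of Corollary~\ref{cor:real}.

A flat 1-form $\omega$ for this connection satisfies $\partial_y\omega=-s\sum_k\mu_k\frac{\ell_k(y)}{\ell_k}\,\omega\circ P_k$. The function $F=\omega(x)$ then has $dF=(1-s)\omega$ and is homogeneous of degree $1-s$. For $e=(1,0)$ and $x=(z,1)$ one computes
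\[
P_ke=\big(1+m_k(z-z_k)\big)e-m_kx,\qquad\sum\mu_km_k=0 .
\]
It follows that $F(z)$ satisfies
\begin{equation}\label{eq:ode}
F''+s\,\frac{\Pi'}{\Pi}\,F'-s(1-s)\,q\,F=0 .
\end{equation}
For $s\neq1$ this identifies the solutions of \eqref{eq:ode} with the flat 1-forms.

\emph{An invariant function.} The $P_k$ with $z_k\neq\infty$ generate $\End(p^\perp)$. So the monodromy of \eqref{eq:ode} is irreducible for small $s\neq0$, and hence for all $s$ outside a discrete set. For real $s$ outside this set, the trace identity gives a non-zero invariant Hermitian form.

Invariance is a system of linear equations with coefficients real-analytic in $s$. It therefore has a solution that is real-analytic near $s=1$. After dividing by a power of $s-1$, this solution is non-zero at $s=1$. We obtain single-valued real functions
\[
\Phi_s=\sum_{c,d}h^{cd}(s)\,F_c\overline{F_d},\qquad\Phi_1\not\equiv0,
\]
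where $F_1,F_2$ is a basis of solutions depending holomorphically on $s$.

Near $z_k$, equation \eqref{eq:ode} has Frobenius solutions $F^0$ and $F^1$ with exponents $0$ and $1-s\mu_k$. For $s$ near 1, single-valuedness forces
\[
\Phi_s=h_0(s)|F^0|^2+h_1(s)|F^1|^2 .
\]
At $s=1$ we may take $F^0=1$ and $F^1=f_k:=\int_{z_k}^z\Pi^{-1}dz$. By homogeneity, $|z|^{2s-2}\Phi_s$ is the corresponding function in the chart $1/z$. So $\Phi_1$ is continuous on the sphere, and $\partial_z\partial_{\bar z}\Phi_1=h_1(1)|\Pi|^{-2}$ has a constant sign. By the maximum principle, $\Phi_1$ is constant and $h_1(1)=0$. Normalize so that $\Phi_1=1$.

\emph{The first variation.} Let $\Psi=-\partial_s\Phi_s|_{s=1}$. The function $\Phi_s$ satisfies \eqref{eq:ode} in the variable $z$. Differentiating at $s=1$ gives
\[
(\Pi\Psi_z)_z=\Pi q .
\]
Near $z_k$, the function $\Psi$ is $c|f_k|^2$ plus a harmonic function, for a real constant $c$. Thus $\Psi_{z\bar z}=c|\Pi|^{-2}$. By analytic continuation this holds everywhere, with the same $c$. At infinity, $\Psi-\log|z|^2$ has the same local form in the chart $1/z$, or is smooth if $\infty$ is not one of the $z_k$. Green's formula then gives $cI=\pi$.

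Finally, $G=\Pi\Psi_z$ satisfies $dG=\Pi q\,dz+c\,\overline{\Pi^{-1}dz}$. Near $z_k$ it is $c\overline{f_k}+O(|\Pi|)$, so it tends to 0 at both ends of the segment. Integrating $dG$ gives \eqref{eq:period}.
\end{proof}

\subsection{Separation}

Define the distance between two lines of $\PP^2$ by $d(i,j)=\sqrt{1-\tr(P_iP_j)}$. For lines through $p$, this is the chordal distance
\[
d(z_i,z_j)=\frac{|z_i-z_j|}{\sqrt{(1+|z_i|^2)(1+|z_j|^2)}} .
\]

\begin{proposition}\label{prop:separation}
For each $r\geq3$ there is $\delta(r)>0$ with the following property. Suppose that at most $r$ lines pass through $p$, and that $\mu_k\leq1-1/(2r^2)$ for all $k$. If $\mu_i\geq1/r^2$, then $d(i,j)\geq\delta(r)$ for all $j\neq i$.
\end{proposition}

\begin{proof}
Put $\nu=1/r^2$ and $\eta=1/(2r^2)$. Call $z_k$ \emph{large} if $\mu_k\geq\nu$. Let $\epsilon$ be the least distance from a large point to any other marked point, and suppose it is attained at the large point $z_i$. It suffices to bound $\epsilon$ from below, so assume $r\epsilon\leq1$.

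\emph{An upper bound for $I$.} Put $y_k=d(z,z_k)^2$. Then $|\Pi|=(1+|z|^2)\prod y_k^{\mu_k/2}$. The identity $\sum\mu_kP_k=1$ gives $\sum\mu_k(1-y_k)=1$. Let $y=\min_ky_k$ and $y_0=\max(y,\epsilon^2/4)$. Since $y_k\log(1/y_k)\leq1/e$,
\[
\log\frac1{y_k}\leq(1-y_k)\log\frac1{y_0}+\frac1e+\log^+\frac{y_0}{y_k}.
\]
The points with $y_k<y_0$ are less than $\epsilon$ apart. So either there is only one of them, or none of them is large. In both cases their total weight is at most $1-\eta$. Multiplying by $\mu_k$ and summing,
\[
\prod_ky_k^{-\mu_k}\leq\frac3{y_0}\Big(\frac{y_0}y\Big)^{1-\eta}.
\]
Each $y_k$ pushes the measure $d\mathrm{Area}/(1+|z|^2)^2$ forward to $\pi\,dy$ on $[0,1]$. Integrating over the regions nearest to each $z_k$ gives
\begin{equation}\label{eq:upper}
I\leq3\pi r\Big(\frac1\eta+2\log\frac2\epsilon\Big).
\end{equation}
Note that $I$ does not depend on the unitary coordinates.

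\emph{A lower bound for $I$.} Start at $z_i$ and pass repeatedly to a nearest neighbour, stopping when the step would no longer shrink. The last step joins two points $z_a,z_b$, with $b\neq i$, that are nearest neighbours of each other. The short arc between them lies within distance $r\epsilon$ of $z_i$. Choose the coordinates so that $z_a=-t$ and $z_b=t$ with $0<t\leq1$.

No other $z_k$ lies in $|z|<t$, since it would be closer to $z_b$ than $z_a$ is. The formula for $d$ then gives $|z_k\pm t|\geq2t$. Hence $z_k$ is at Euclidean distance at least $\sqrt3\,t$ from the segment $[-t,t]$, and the segment subtends an angle at most $\pi/3$ at $z_k$.

So $\arg\Pi$ varies by at most $2\pi/3$ along the segment. With $M=2(r\epsilon)^\nu$, we also have $|\Pi|\leq M\min(1,|z-t|^{\mu_b})$ there. Therefore
\[
\Big|\int_{-t}^t\Pi^{-1}dz\Big|\geq\frac12\int_{-t}^t|\Pi|^{-1}dz\geq\frac tM .
\]

Since $\Pi$ vanishes at both ends, $q$ may be replaced in \eqref{eq:period} by
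\[
q-m_a\frac{\Pi'}\Pi=\sum_{k\neq a}\frac{\mu_k(m_k-m_a)}{z-z_k}.
\]
The map $z\mapsto\bar z/(1+|z|^2)$ is 1-Lipschitz. For $k\neq a,b$ this gives $|m_k-m_a|\leq3|z-z_k|$ on the segment, so these terms contribute at most $12tM$ to the integral. The term $k=b$ contributes at most $2tM(2t)^{\mu_b}\leq4tM$. Now \eqref{eq:period} gives $\pi t/(IM)\leq16tM$, that is,
\[
\pi\leq64\,I\,(r\epsilon)^{2\nu}.
\]

Combining this with \eqref{eq:upper},
\[
1\leq192\,r\,(r\epsilon)^{2/r^2}\Big(2r^2+2\log\frac2\epsilon\Big).
\]
The right side tends to 0 with $\epsilon$. So $\epsilon$ is bounded below in terms of $r$.
\end{proof}

\section{Ball quotient arrangements in $\PP^2$}\label{sec:proofs}

\emph{Proof outline.} Proposition~\ref{prop:separation} fails only at a point where one line carries almost half of the weight. That line is then heavier than any two nearby lines through the point. This allows a downward induction on weights, which proves Theorem~\ref{main-dunkl}. Theorem~\ref{main} follows at once. For Theorem~\ref{main-chl}, it remains to treat arrangements with a symmetry of large order.

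\subsection{Bounded multiplicities}

\begin{proof}[Proof of Theorem~\ref{main-dunkl}]
Assume $r\geq3$, and scale the weights so that the largest is 1. Call a line \emph{heavy} if its weight is at least $1/r$. Let $\delta=\min(\delta(r),\frac12)$.

\emph{Claim. If $L_i\neq L_j$ are heavy and $d(i,j)<\delta$, then $p=L_i\cap L_j$ lies on a third line $L_h$ with $\kappa_h\geq\kappa_i+1/(2r)$.}

By (D3), $p$ is a multiple point. Since $\kappa_p\leq r/2$, we have $\mu_i\geq1/r^2$. By Proposition~\ref{prop:separation}, some $h\ni p$ has $1-\mu_h<1/(2r^2)$, and so $\kappa_p-\kappa_h<1/(4r)$. If $h$ were $i$ or $j$, then \eqref{eq:local} would give $\tr(P_iP_j)<\frac14$, contradicting $d(i,j)<\frac12$. Thus
\[
\kappa_i+\kappa_j\leq2\kappa_p-\kappa_h<\kappa_h+\frac1{2r}.
\]
Since $\kappa_j\geq1/r$, the claim follows.

Cover the space of lines in $\PP^2$ by $B$ sets of diameter less than $\delta$, where $B$ depends only on $r$. Let $n(t)$ be the number of lines of weight at least $t$. Each $L_h$ meets $L_i$ in one point, and that point lies on at most $r$ lines. So the claim gives
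\[
n(t)\leq B\Big(1+r\,n\big(t+\tfrac1{2r}\big)\Big)\qquad\text{for }t\geq1/r .
\]
Since $n(t)=0$ for $t>1$, there are at most $(2rB)^{2r}$ heavy lines.

Let $L_1$ have weight 1. At each multiple point of $L_1$, the other lines have total weight greater than 1 by \eqref{eq:local}, so one of them is heavy. Hence $L_1$ has at most $(2rB)^{2r}$ multiple points. By (D3), the lines meeting $L_1$ in double points all pass through the point $[\alpha_1]$, so there are at most $r$ of them. Altogether,
\[
|\cA|\leq1+r+r(2rB)^{2r}.
\]
There are thus finitely many incidence patterns, and Corollary~\ref{cor:rigid} finishes the proof.
\end{proof}

\subsection{The Schwarz condition}\label{sec:schwarz}

A \emph{homology} with centre $c$ is an element of $\PU(V)$ that fixes the point $c$ and each point of the line $c^\perp$, called its axis. A Dunkl system on $\CC^3$ satisfies the \emph{Schwarz condition in codimension one} \cite[\S4]{CHL} if the following hold.
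\begin{itemize}
\item If $\kappa_i<1$, then $1-\kappa_i$ is rational. If $g_i$ is its numerator, then a homology of order $g_i$ with axis $L_i$ preserves the weighted arrangement.
\item If $p$ is a multiple point with $\kappa_p>1$, then $\kappa_p-1$ is rational. If $g_p$ is its numerator, then a homology of order $g_p$ with centre $p$ preserves the weighted arrangement.
\end{itemize}
In these two cases $\kappa_i\geq1/(g_i+1)$ and $\kappa_p\leq g_p+1$ respectively.

The connection $\nabla^1$ induces a projective structure on $U$. Say that a lattice $\Gamma$ \emph{uniformizes} the system if it is the holonomy group of this structure, the developing map takes values in $\BB^2$, and the induced map $U\to\BB^2/\Gamma$ has image of full measure. The lattices constructed in \cite[\S6]{CHL} are of this kind, up to finite index.

\begin{lemma}\label{lem:monomial}
If some $g_i$ or $g_p$ is at least $84$, then $\cA$ is monomial. Moreover, the system is invariant under the group $T_m$ of order $m^2$ in $\PU(V)$ that multiplies the coordinates by $m$-th roots of unity.
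\end{lemma}

\begin{proof}
Let $G<\PU(V)$ be the group of symmetries of the weighted arrangement. By irreducibility it permutes the lines faithfully, so it is finite. Call a point \emph{special} if it is the centre of a homology in $G$ of order at least 6.

Distinct special points are orthogonal. Indeed, the two homologies act as rotations on the line joining their centres, and a finite subgroup of $\mathrm{SO}_3$ has at most one axis of order at least 6.

Let $c_1$ be the centre of a homology in $G$ of order $g\geq84$. Let $L_j\neq c_1^\perp$ be a line of $\cA$ not passing through $c_1$. Then $[\alpha_j]$ is neither equal nor orthogonal to $c_1$, so it is not special. Hence $\kappa_j\geq1/6$. The $g$ images of $L_j$ under the powers of the homology are distinct and pass through $p=L_j\cap c_1^\perp$. So $\kappa_p\geq g/12\geq7$, and $p$ is special.

It follows that every line of $\cA$ passes through a vertex of some orthogonal frame $c_1,c_2,c_3$. Call a line \emph{inner} if it passes through exactly one vertex. By irreducibility, at least two vertices lie on inner lines.

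Inner lines through different vertices are not orthogonal. By (D3), they meet on an inner line through the third vertex. Let $S_1,S_2,S_3\subset\CC^*$ be the sets of values of $y/z$, $z/x$ and $x/y$ on the three families of inner lines. Whenever $s_1s_2s_3=1$ and two of the $s_a$ lie in the corresponding sets $S_a$, so does the third. After rescaling the coordinates we may assume $1\in S_a$ for all $a$. Then the three sets equal one finite subgroup of $\CC^*$, and $\cA$ is monomial.

The group $T_m$ is unitary, and it is transitive on the triple points with $xyz\neq0$. At such a point the three projections $P_i$ are linearly independent, so (D2) determines the ratios of the three weights. Hence the weights are constant on each family of inner lines.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-chl}]
If all $g_i$ and $g_p$ are at most 83, then $\kappa_i\geq1/84$ for all lines and $\kappa_p\leq84$ at all multiple points. So at most $2\cdot84^2$ lines pass through any point. By Theorem~\ref{main-dunkl} there are finitely many such arrangements. By Lemma~\ref{lem:volume}, their uniformizing lattices lie in finitely many conjugacy classes.

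Otherwise Lemma~\ref{lem:monomial} applies. Remove the coordinate lines from $U$ and divide by $T_m$. The projective structure descends to the quotient, which is the complement $U_Q$ of the complete quadrilateral for every $m$.

Suppose $\Gamma$ uniformizes the system. The holonomy group $\Gamma'$ of $U_Q$ contains $\Gamma$ as a normal subgroup of finite index. So $\Gamma'$ preserves the limit set of $\Gamma$, hence the ball, and it is a lattice. The map $U_Q\to\BB^2/\Gamma'$ has image of full measure. By Lemma~\ref{lem:volume} with $S=U_Q$, there are finitely many possibilities for $\Gamma'$ up to conjugacy.
\end{proof}

\subsection{The main theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
By Propositions~\ref{prop:prop} and~\ref{prop:dunkl}, a ball quotient arrangement carries an irreducible Dunkl system with positive weights and has at most 8 lines through each point. By Theorem~\ref{main-dunkl}, there are finitely many possibilities for $\cA$.

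For each of them, $U$ is a Zariski-open subset of $\BB^2/\Gamma$ over which $\Gamma$ acts freely. By Lemma~\ref{lem:volume}, there are finitely many possibilities for $\Gamma$ up to conjugacy.

If $b_C$ is finite, the inertia group of a curve over $C$ is cyclic of order $|b_C|$ and has a fixed point in $X$. It therefore lifts to a subgroup of $\Gamma$ of the same order. The finite subgroups of $\Gamma$ have order at most the index of $\pi_1(X)$, or of any other torsion-free subgroup of finite index. So each $\Gamma$ allows only finitely many weights.
\end{proof}

\end{document}
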